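\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Tet}{\mathrm{Tet}}
\newcommand{\Tr}{\mathrm{Tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{The Topological Invariance of the Turaev-Viro Sum Away from Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Frohman and Kania-Bartoszynska showed that the Turaev-Viro state sum of an
efficient ideal triangulation can be summed for $0<t<1$. We prove that, when no
boundary component is a sphere, the result does not depend on the triangulation.
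It is the Euler characteristic of a homology theory built from the surfaces in
the manifold. We also prove that any two $1$-efficient triangulations of a
manifold have the same 3D index, for any number of cusps and all boundary data.
\end{abstract}
\maketitle

\section{Introduction}
This paper proves that the Turaev-Viro sum of a three-manifold, taken away from
roots of unity, is a topological invariant. At such values of the parameter the
state sum of \cite{TV} has infinitely many terms. Frohman and Kania-Bartoszynska
\cite{FK} proved that it converges, after a normalization, if the ideal
triangulation is efficient. They did not compare the sums of different
triangulations. The difficulty is that a sequence of $2$--$3$ moves between two
efficient triangulations may create normal spheres or tori along the way, and
then the sum diverges.

When the boundary consists of tori, Garoufalidis and van der Veen \cite{GV}
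identified the sum with the 3D index of Dimofte, Gaiotto and Gukov \cite{DGG},
whose invariance was predicted by physics. The index is defined exactly for the
$1$-efficient triangulations \cite{GHRS}. It is known to be constant on a class
of triangulations obtained from the Epstein-Penner decomposition \cite{GHRS},
and on triangulations with a strict angle structure \cite{GK}. The general case
is described as open in \cite{CHR}. We know of no earlier invariance theorem for
boundary of higher genus.

We prove invariance for all efficient triangulations. The boundary may have any
number of components of any positive genus, and may carry any system of curves.
We also prove the invariance of the 3D index in full. Spherical boundary, the
third case of the theorem in \cite{FK}, is not treated, and neither are closed
manifolds.

The idea is to replace the sum by a chain complex of surfaces. The complex
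exists for every triangulation, efficient or not, and its homology is unchanged
by a $2$--$3$ move. It is filtered by the number of times a surface meets the
edges, and the Euler characteristics of the graded pieces are the terms of the
state sum. Efficiency is needed only at the two ends of the sequence of moves,
where it makes the homology finitely generated in each degree.

The complex is a derived form of the Bar-Natan skein module of Asaeda and
Frohman \cite{AF}, in the spirit of blob homology \cite{MW}. The dg category that
we attach to an annulus is that of Hogancamp, Rose and Wedrich \cite{HRW}, who
related their categories to spin networks and conjectured an extension to
three-manifolds. Treating a $2$-handle by cabling follows \cite{MN}. We rely on
the projectors of Cooper and Krushkal \cite{CK}, and our stability argument is
akin to Rozansky's \cite{Ro}.

Section \ref{prel} recalls the sums and collects some algebra. Section
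\ref{nets} bounds the homology of tetrahedral nets and studies its limiting
behavior. The homology of a three-manifold is constructed in Section
\ref{homology} and compared with spinal surfaces in Section \ref{spinal}. The
last section states and proves the invariance theorem.

\section{Preliminaries}\label{prel}
\subsection{Spines and State Sums}
Let $M$ be a compact connected oriented three-manifold whose boundary is
nonempty and contains no spheres. Denote its torus boundary components by
$\partial_1,\dots,\partial_r$, where $r\geq0$. Let $C$ be a system of disjoint
simple closed curves on $\partial M$. An ideal triangulation $T$ is
{\em efficient} (or $1$-efficient) if it has no normal spheres and its only
normal tori are the $\partial_i$. By doubling one-sided surfaces, every other
connected closed normal surface then has negative Euler characteristic.

Let $S$ be the spine dual to $T$. Project $C$ to $S$ in general position, so
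that each component crosses an edge. The projection cuts the faces of $S$ into
disks. Attaching the annuli swept out by the projection gives the augmented
spine $S(C)$ of \cite{FK}. Its vertices are the {\em old} vertices of $S$ and the
{\em new} ones on the projection of $C$. A {\em coloring} $F$ assigns an integer
$u_f\geq0$ to each disk face $f$, and $1$ to each annulus, so that the triple at
each edge is admissible. Its contribution is
\begin{equation}
E(F)=\frac{\prod_f\Delta_{u_f}\prod_w\Tet_w}{\prod_D\theta_D},
\end{equation}
where $w$ runs over the vertices, $D$ runs over the interior edges, and the
factors are the evaluations of \cite{KL} at $A=t$. Put $q^{1/2}=t^2$ and
$v=-t^2$, so that $\Delta_1=v+v^{-1}$. We expand everything in $\Z((v))$.

Let $m_D$ be half the sum of the three colors at $D$. The six colors at $w$ label
a tetrahedral net. Let $C_1\geq C_2\geq C_3$ be its column sums, that is, the
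sums of opposite labels, and set
\[ a_w=\tfrac12(C_1-C_2),\qquad b_w=\tfrac12(C_1-C_3),\qquad
N_w=\tfrac12(C_2+C_3).\]
The net carries at most $N_w$ circles, and exactly $N_w$ if $a_w=0$
\cite[Section 2.2]{FK}. Define
\begin{equation}
\begin{split}
L(F)&=\sum_Dm_D-\sum_wN_w-\sum_fu_f=\frac12\sum_wC_{1,w}-\sum_fu_f,\\
Q(F)&=L(F)+\sum_wa_wb_w .
\end{split}
\end{equation}
This $Q$ is half the function of the same name in \cite{FK}.

Each $\partial_i$ is carried by $S$, so it can be added to a coloring. Call two
colorings equivalent if they differ by an integer combination of the
$\partial_i$. Set
\begin{equation}\label{Z}
E_\infty(F)=\lim_{k\to\infty}E\Big(F+k\sum_i\partial_i\Big),\qquad
Z_T(M,C)=\sum_{[F]}E_\infty(F),
\end{equation}
where the sum is over equivalence classes. We will see that the limits and the
sum converge $v$-adically if $T$ is efficient. For $r=0$, $Z_T$ is the whole
state sum, as in part (i) of the theorem of \cite{FK}. If $\partial M$ is one
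torus, it is the series $Z_\infty$ of part (ii).

An edge of $S(C)$ in the projection of $C$ has colors $(n+1,n,1)$. It co-orients
$C$ toward the color $n+1$. We call $F$ {\em coherent} on $\partial_i$ if these
co-orientations agree along each component of $C\cap\partial_i$.

\subsection{The 3D Index}
Suppose that $\partial M$ consists of tori. We use the description of the index
in \cite{GHHR}; see also \cite{CHR}. A vector $x$ assigns a number to each of the
three quad types in each tetrahedron $\sigma$. The real solutions of the
$Q$-matching equations are spanned by the following vectors.
\begin{itemize}
\item For an edge $e$, the vector $X_e$ counts the occurrences of $e$ facing each
quad type.
\item The vector $X_\sigma$ is $(1,1,1)$ in $\sigma$ and zero elsewhere.
\item For an oriented essential normal curve $c$ on $\partial M$, the vector
$X_c$ counts, with signs, the turns of $c$ around the edges facing each quad
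type.
\end{itemize}
The formal Euler characteristic $\chi$ and the boundary $\partial$ are linear.
They satisfy $\chi(X_e)=-2$, $\chi(X_\sigma)=-1$, $\chi(X_c)=0$ and
$\partial X_c=2[c]$, and the kernel of $\partial$ is spanned by the $X_e$ and
$X_\sigma$. An integer solution determines a spun normal surface, possibly
singular, and hence a class in $H_2(M,\partial M;\Z/2)$.

For $\gamma\in H_1(\partial M;\Z)$ and $\alpha\in H_2(M,\partial M;\Z/2)$, the
index is
\begin{equation}
\cI^\alpha_T(\gamma)=\sum_xv^{-\chi(x)}\prod_\sigma J(x_\sigma).
\end{equation}
The sum is over integer solutions of class $\alpha$ with $\partial x=\gamma$,
modulo the $X_\sigma$. The series $I_T(m,e)$ of \cite{DGG} are among these. The
tetrahedron index $J$ is symmetric and satisfies
$J(a+1,b+1,c+1)=v^{-1}J(a,b,c)$. By \cite{GV},
\begin{equation}\label{J}
J(0,a,b)=(q;q)_\infty\sum_{n\geq0}
\frac{(-1)^nq^{n(3n+1)/2+n(a+b)+ab/2}}{(q;q)_n(q;q)_{n+a}(q;q)_{n+b}}
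\qquad(a,b\geq 0).
\end{equation}

\subsection{Dotted Surfaces and Projectors}
All vector spaces are over $\Q$. Let $c$ be a closed one-manifold on the boundary
of a ball. Let $V(c)$ be spanned by the dotted surfaces in the ball bounded by
$c$, modulo isotopy and Bar-Natan's relations \cite{BN}. These say that a sphere
is $0$, a sphere with one dot is $1$, two dots on a component give $0$, and a
neck may be cut, with a dot placed on either side in turn. A basis of $V(c)$ is
given by filling each circle with a disk, dotted or not.

The {\em degree} of a dotted surface is twice the number of dots minus its Euler
characteristic. We write $v^s$ for a shift of degree by $s$. Complexes also have
a homological grading, and their differentials preserve degree. A cobordism can
be read in either direction, so all our complexes may be treated as covariant in
each of their boundary curves.

A {\em matching} is a crossingless tangle without loops in a polygon. A
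{\em turnback} is an arc with both ends on one side. The matchings on $2m$ points
form a graded category $\cB$, with $\cB(y,y')=v^mV(y\cup y')$.

Let $U_1,\dots,U_{n-1}$ be the Temperley-Lieb generators. We use the following
facts about the Cooper-Krushkal projector $P_n$; see \cite{CK} and
\cite[Theorem 2.44]{Ho}.
\begin{itemize}
\item[{\bf(P1)}] $P_n$ is a complex of shifted matchings, bounded below. The
identity is a subcomplex, and all other terms have turnbacks. The composite of
$P_n$ with a turnback is contractible. These properties determine $P_n$ up to
homotopy equivalence under the identity. Its Euler characteristic is the
Jones-Wenzl idempotent.
\item[{\bf(P2)}] $P_n$ can be chosen to have an increasing filtration that starts
with $P_{n-1}\otimes1$, and whose further quotients are homological shifts of
\[v^s(P_{n-1}\otimes1)U_{n-1}U_{n-2}\cdots U_{n-j},\qquad s\geq j\geq1.\]
Each $s$ occurs at most once. The first quotient has $s=j=1$ and is attached by a
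saddle. The others with $j=1$ have $s\geq2n-1$.
\end{itemize}
We call the inclusion $P_{n-1}\otimes1\to P_n$ {\em absorption}. By (P1) it is,
up to homotopy, the only map extending the inclusion of the identity. We may
therefore use any mirror image of (P2). By induction, each term of $P_n$ is
$v^sx$, where $x$ is a matching given by a word of length at most $s$ in the
$U_i$, and finitely many terms have a given $s$.

\subsection{Bar Complexes}
For a dg category $\cA$ and a bimodule $N$, write
\[B(N,\cA)=\bigoplus N(a_0,a_p)\otimes\cA(a_0,a_1)\otimes\dots\otimes
\cA(a_{p-1},a_p)\]
for the bar complex. If $N=X\otimes Y$ we write $B(X,\cA,Y)$. The Yoneda lemma
says that $B(\cA(c,-),\cA,Y)\to Y(c)$ is a quasi-isomorphism. We pass between
diagonals of multisimplicial vector spaces and tensor products of complexes by
the Eilenberg-Zilber shuffle map.

A complex is {\em tame} if its homology is finite dimensional in each degree and
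vanishes in low degrees. It then has an Euler characteristic $\chi\in\Z((v))$. A
tame dg algebra is {\em connected} if its homology in degrees $\leq0$ is one
dimensional. That part of the homology is then spanned by the unit.

\begin{lemma}\label{bar}
Let $\cA$ be a connected dg algebra, and let $N$ be a tame bimodule with homology
in degrees $\geq\nu$. Then $B(N,\cA)$ is tame, its homology lies in degrees
$\geq\nu$ and agrees with that of $N$ in degree $\nu$, and its Euler
characteristic is $\chi(N)/\chi(\cA)$. Suppose that a map between two such pairs
is an isomorphism on $H(\cA)$ in degrees $<k$ and on $H(N)$ in degrees $<\nu+k$.
Then it is an isomorphism on $H(B(N,\cA))$ in degrees $<\nu+k$.
\end{lemma}

\proof Filter by $p$. The second page is the homology of the normalized complex
$\bigoplus_pH(N)\otimes(H(\cA)_{>0})^{\otimes p}$, which is finite dimensional in
each degree. All the assertions can be read from this complex. \qed

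In the next lemma $\cA$ and $N$ may be restricted from a larger category, in
which the terms of $\hat c$ lie.

\begin{lemma}\label{quot}
Let $\cA$ consist of a full subcategory $\cA'$ and one more object $c$. Let
$\hat c$ be a complex of objects, bounded below, that has $c$ as a subcomplex.
Assume that its other terms are isomorphic, in the category $H_0$, to sums of
shifts of objects of $\cA'$. Assume also that $\cA(a,\hat c)$ is acyclic for all
$a\in\cA'$. Then
\[B(N,\cA)/B(N,\cA')=B(\bar N,\bar\cA)\]
for a dg algebra $\bar\cA$ and a bimodule $\bar N$, and as complexes
$\bar\cA\simeq\cA(c,\hat c)$ and $\bar N\simeq N(\hat c,\hat c)$.
\end{lemma}

\proof For a one-sided module $X$, let $\Phi X(y)$ be the cone of
$B(X,\cA',\cA(-,y))\to X(y)$. The quotient is spanned by the chains in which $c$
occurs. Break each chain at the occurrences of $c$. The inner segments span
$\bar\cA=\Phi(\cA(c,-))(c)$, which is an algebra under concatenation and
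composition at $c$. The two outer segments span $\bar N$, obtained by applying
$\Phi$ to both variables of $N$. This gives the equality.

By the Yoneda lemma $\Phi X$ is acyclic on $\cA'$. Hence
$\Phi X(c)\to\Phi X(\hat c)$ is a quasi-isomorphism. So is
$X(\hat c)\to\Phi X(\hat c)$, because $\cA(a,\hat c)$ is acyclic for $a\in\cA'$.
\qed

These identifications are natural for functors that respect $\cA'$ and $c$,
provided that the image of $\hat c$ is mapped to the new $\hat c$ by a chain map
extending the identity of $c$.

\section{Details on Nets}\label{nets}
\subsection{Bounding a Tetrahedral Net}
A {\em net} $\cN$ is a crossingless diagram on the sphere, some of whose parallel
strands pass through boxes containing projectors. Applying $V$ gives a tame
complex $V(\cN)$, whose Euler characteristic is the evaluation of \cite{KL}. Let
$c(\cN)$ be the number of circles left when all projectors are replaced by
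identities.

\begin{lemma}\label{circles}
$V(\cN)$ lies in degrees $\geq-c(\cN)$. Expand the projectors into words. If $j$
of the letters of a term join $j+1$ distinct circles into one, then that term
lies in degrees $\geq-c(\cN)+2j$.
\end{lemma}

\proof A term with shift $v^s$ is obtained from the $c(\cN)$ circles by at most
$s$ disjoint saddles, one for each letter. Perform the $j$ given saddles first.
Each of the others creates at most one circle, so at most $c(\cN)+s-2j$ circles
result. \qed

Let $\Theta$ be a theta net with $m$ circles, and let $\Tr P_n$ be the closure of
$P_n$. In these nets adjacent strands of a box lie on distinct circles. So
$v^mV(\Theta)$ and $v^nV(\Tr P_n)$ are one dimensional in degrees $\leq0$.

We name the edges of a tetrahedral net as follows. The edges $g,h$ are opposite,
and the four vertices are $(n_1,n_2,h)$, $(n_3,n_4,h)$, $(n_2,n_3,g)$ and
$(n_4,n_1,g)$. The same letters denote the labels. The next bound lifts the
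estimate of \cite[Section 3.1]{FK} to homology.

\begin{prop}\label{tet}
The homology of a tetrahedral net, with a projector on each edge, lies in degrees
$\geq ab-N$.
\end{prop}

\proof Choose the names so that $g+h=C_1$. Take a disk $\Omega$ containing the
edge $h$ and its two vertices, but no other box. Its boundary has four sides,
with $n_1,\dots,n_4$ points, for a total of $2N$. Filter by the terms $v^sx$ of
$P_h$, keeping the other five projectors. Each term gives a matching $y$ in
$\Omega$. Every circle of the resulting net crosses $\partial\Omega$ at least
twice. By Lemma \ref{circles} it is enough to show that the term is acyclic
unless $s\geq ab$.

If $y$ has a turnback, the term is acyclic. Suppose it has none. Then the caps of
$x$ at one end are nested around the gap between the strands going to sides $1$
and $2$. At the other end they are nested around the gap between the strands
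going to sides $4$ and $3$. Let $m$ be the number of caps at each end. The two
gaps are at positions $(h+n_1-n_2)/2$ and $(h+n_4-n_3)/2$, which differ by
$(C_2-C_3)/2=b-a$.

Let $y_{ij}$ be the number of arcs joining sides $i$ and $j$. Let $g'$ be the
number of arcs joining sides $\{2,3\}$ to sides $\{4,1\}$. Then
\[h-2m=y_{23}+y_{14}+y_{13}+y_{24},\qquad g'=y_{12}+y_{34}+y_{13}+y_{24}.\]
Since $y_{13}y_{24}=0$, we get $h-2m+g'=\max(n_1+n_3,n_2+n_4)=C_2$. If $g'<g$,
then $P_g$ is composed with tangles that pass through fewer than $g$ strands, so
the term is acyclic. Otherwise $2m\geq C_1-C_2$, that is, $m\geq a$.

Now add up the horizontal distances between the two ends of each arc of $x$. A
word of length at most $s$ gives at most $2s$. The caps at each end give $m^2$.
The through strands give at least the difference between the sums of their
positions at the two ends, which is $2m(b-a)$. Therefore
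$s\geq m(m+b-a)\geq ab$. \qed

\subsection{Adding a Strand}
\begin{lemma}\label{absorb}
Single out a box $P_n$ in a net $\cN$. Let $\cN'$ be the net with
$P_{n-1}\otimes1$ in its place.
\begin{itemize}
\item[{\bf(i)}] Suppose that the last $k+1$ strands of the box lie on distinct
circles, and run in parallel from one end of the box into another box. Then the
cone of $V(\cN')\to V(\cN)$ has homology in degrees $\geq-c(\cN)+2k$.
\item[{\bf(ii)}] Suppose that the last strand closes up to an innermost circle
meeting no other box. Let $\cN''$ be $\cN'$ without this circle. Then the cone of
the map $v^{-1}V(\cN'')\to V(\cN)$, given by birth of the circle and absorption,
has homology in degrees $\geq-c(\cN)+2n$.
\end{itemize}
\end{lemma}

\proof {\bf(i)} Use (P2), with the words $U_{n-1}\cdots U_{n-j}$ facing the other
box. If $j\leq k$, the word presents a turnback to that box and the quotient is
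acyclic. If $j>k$, Lemma \ref{circles} applies to the letters
$U_{n-1},\dots,U_{n-k}$.

{\bf(ii)} After the last strand is closed, the quotients in (P2) become
$v^sP_{n-1}U_{n-2}\cdots U_{n-j}$. These are acyclic for $j\geq2$. The first term
of the filtration is $V(\cN')=v^{-1}V(\cN'')\oplus vV(\cN'')$, and birth is the
inclusion of the first summand. The saddle maps the quotient with $s=1$
isomorphically onto the second summand, modulo the first. There remain copies of
$v^sV(\cN'')$ with $s\geq2n-1$. Finally, $c(\cN'')=c(\cN)-1$. \qed

\section{A Homology of Surfaces}\label{homology}
\subsection{The Complex}
A {\em tunnel system} $\Gamma$ is a finite set of disjoint proper arcs in $M$,
with ends off $C$, whose exterior $W$ is a handlebody. The edges of an ideal
triangulation form one. Each arc $e$ determines an annulus in $\partial W$, its
{\em tube}. A {\em disk system} $\cD$ is a finite set of disjoint proper disks
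that cut $W$ into balls. We require them to be transverse to $C$, and to meet
each tube in a nonempty set of spanning arcs. Inessential and parallel disks are
allowed.

Choose integers $p_e\geq0$ and $p_D\geq0$ for $e\in\Gamma$ and $D\in\cD$. Take
$p_e+1$ concentric tubes around $e$. Take $p_D+1$ parallel copies of $D$, and
extend them radially as far as the innermost tubes. These {\em walls} cut $M$
into balls. A {\em state} places some number of parallel meridians on each tube.
It also places a matching on each polygon into which the tubes cut the copies of
the disks, joining the points where the meridians and $C$ meet that polygon.
Together with $C$, a state gives a closed one-manifold $c_B$ on the boundary of
each ball $B$. Form
\[\bigoplus_{\text{states}}\ \bigotimes_BV(c_B).\]
A basis element glues up to a dotted surface in $M$ with boundary $C$. We give
the element the degree of that surface.

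Erasing a tube or a copy of a disk merges balls into balls. When an innermost
tube is erased, we erase the parts of the disks inside the next tube as well.
Taking unions of surfaces defines a linear map for each erasure. If a loop
appears in a remaining polygon, we remove it by cutting the neck on both sides
and evaluating the resulting sphere. This contracts two tensor factors, exactly
as erasing that polygon would. Hence the maps do not depend on the order of the
erasures.

Erasures are the face maps of a multisimplicial graded vector space, with one
direction for each arc and one for each disk. The degeneracies double a wall and
insert a product surface.

\begin{definition}
$K(\Gamma,\cD)$ is the total complex of this multisimplicial vector space.
\end{definition}

In the direction of a disk, $K$ is built from bar complexes of the categories
$\cB$. In the direction of an arc $e$ it is also a bar complex, as follows. Let
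$[n]$ denote $n$ meridians. The layer between two consecutive tubes, with its
disk directions, gives a complex $\cK_e([n],[n'])$. Erasing tubes makes these
into a dg category $\cK_e$. The handlebody $W$ gives a module $X$ over all the
$\cK_e$. The ball inside the innermost tube gives the module
$Y_e([n])=V([n])$. Up to the shuffle map,
\begin{equation}\label{Kbar}
K=B\Big(X,\bigotimes_e\cK_e,\bigotimes_eY_e\Big).
\end{equation}

The definitions of $\cK_e$, $X$ and $Y_e$ make sense for any one-manifold on the
tube that is transverse to the disks. The enlarged $\cK_e$ is the dg category of
the annulus in \cite{HRW}. It is proved there that its $H_0$ is the category of
dotted cobordisms in the thickened annulus, modulo isotopy and Bar-Natan's
relations. We need only the following consequence.
\begin{equation}\label{iso}
\parbox{4.6in}{A one-manifold with $j$ essential circles is isomorphic in
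$H_0\cK_e$ to a sum of shifts of $[j]$.}
\end{equation}

Let $G\subset\partial M\times[0,1]$ be a surface that has boundary $C$ at both
ends. Attach the collar to $M$ and extend the arcs and walls vertically. In
general position, and with thin tubes and thickened disks, $G$ is horizontal
inside the tubes and is a product between the copies of a disk. Union with $G$
then defines a chain map $[G]:K\to K$, which commutes with all erasures.

\subsection{Invariance}
Call $e\in\Gamma$ {\em removable} if some proper disk in $W$ crosses the tube of
$e$ exactly once.

\begin{prop}\label{moves}
The homology of $K(\Gamma,\cD)$ does not depend on $\cD$. It is unchanged when a
removable arc is deleted from $\Gamma$. The isomorphisms can be chosen to commute
with any finite collection of maps $[G]$.
\end{prop}

\proof All the isomorphisms will be induced by erasures, and all choices will be
made in general position with respect to the given surfaces $G$. This gives the
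last assertion.

Suppose that $\cD$ and $\cD-\{D\}$ are both disk systems. Erasing all copies of
$D$ gives a map $K(\Gamma,\cD)\to K(\Gamma,\cD-\{D\})$. Fix the simplicial degrees
in the other directions and the state on the other walls. Each polygon of $D$
divides one of the remaining balls in two. For a tangle $c$ on the rest of the
boundary of such a half, the module $y\mapsto V(c\cup y)$ is a sum of shifts of
representable $\cB$-modules. So the Yoneda lemma, applied to one polygon at a
time, shows that the map is a quasi-isomorphism.

Any two disk systems $\cD,\cD'$ are related by adding and deleting disks. To see
this, first add to both a small inessential disk across each tube, and keep these
throughout. An innermost circle or an outermost arc of intersection on $\cD'$
gives a surgery on some $D\in\cD$. Add the one or two proper disks that result.
They cobound a ball with $D$, so $D$ can be deleted, and the intersection has
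been reduced. Once the systems are disjoint, add $\cD'$ and delete $\cD$.

Now let $e$ be removable by means of $D$. We can extend $D$ to a disk system in
which no other disk meets the tube of $e$, and in which every other tube meets a
disk other than $D$. Then $\cD-\{D\}$ is a disk system for $\Gamma-\{e\}$. Erase
all copies of $D$ and all tubes of $e$, and again fix the remaining data. The
polygons of $D$ in the layers of other arcs are handled as above. The ball next
to the tube of $e$ is glued to itself along $D$. The result is a solid torus,
which is a product of the tube with an interval. On its outer annulus the fixed
data give a one-manifold $c$. So this part of the complex is
$B(\cK_e(c,-),\cK_e,Y_e)$, and the erasure is its natural map to $Y_e(c)=V(c)$.
This is a quasi-isomorphism by (\ref{iso}) and the Yoneda lemma. \qed

\begin{prop}\label{inv}
Let $\Gamma$ consist of the edges of any ideal triangulation of $M$, possibly
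with parallel copies. The homology $\cH(M,C)$ of $K(\Gamma,\cD)$, with the
operators $[G]$, depends up to isomorphism only on $(M,C)$. The operator $[G]$ on
homology depends only on the isotopy class of $G$ rel boundary.
\end{prop}

\proof A parallel copy of an arc is removable. An isotopy of $\Gamma$ can be
broken into steps that add a parallel copy of an arc and delete the original, and
the ends may cross $C$ in the process. The edge created by a $2$--$3$ move is
removable, by means of any of the three new triangles. Any two ideal
triangulations with at least two tetrahedra are related by isotopy, $2$--$3$
moves and their inverses. This is the Matveev-Piergallini theorem; see \cite{Am}.
It applies here, since the orientable triangulations with one tetrahedron have
only spherical vertex links. The first assertion now follows from Proposition
\ref{moves}.

An isotopy of $G$ is a composite of isotopies supported over small disks in
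$\partial M$. For each of these we can choose $\Gamma$ and $\cD$ so that the arcs
and walls miss the small disk. The two chain maps are then equal. \qed

Let $o$ be a co-orientation of $C\cap\partial_i$. Let $G_o$ be the following
double curve sum of $C\times[0,1]$ and $\partial_i\times\{\frac12\}$. Along each
double curve, the outer half of $C\times[0,1]$ is joined to the side of the torus
to which $o$ points. The inner half is joined to the other side. Put
\[\tau_o=[G_o],\qquad\tau_i=\sum_o\tau_o .\]
If $C$ misses $\partial_i$, then $\tau_i$ simply adds a copy of $\partial_i$.
These maps preserve both gradings, and those belonging to different tori commute.
Thus $\cH(M,C)$ is a bigraded module over
\[R=\Q[\tau_1,\dots,\tau_r].\]
A state determines the class of its surfaces in $H_2(M,\partial M;\Z/2)$.
Erasures and the $\tau_o$ preserve this class, so
$\cH=\bigoplus_\alpha\cH^\alpha$.

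\section{Spinal Surfaces}\label{spinal}
\subsection{The Contribution of a Coloring}
Use the handle decomposition of $M$ given by $S(C)$. There is an arc for each
disk face, parallel to an edge of $T$. There is a disk for each interior edge,
and a ball for each vertex. Filter $K$ by the largest number of meridians on a
tube of each arc. For a vector $F=(u_f)$, let $\gr_F$ be the subquotient in which
these maxima are exactly the $u_f$.

\begin{prop}\label{graded}
The complex $\gr_F$ is acyclic unless $F$ is a coloring. In that case it is tame,
its homology lies in degrees $\geq Q(F)$, and $\chi(\gr_F)=E(F)$.
\end{prop}

\proof We begin with the tubes. Take an arc $e$ with maximum $n$. Apply Lemma
\ref{quot} to the objects $[0],\dots,[n]$ of $\cK_e$, with $c=[n]$. Let $\hat c$
be $[n]$ with a copy of $P_n$ inserted between each two consecutive disks. The
other terms of $\hat c$ have fewer than $n$ essential circles, so (\ref{iso})
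gives the first hypothesis. For $j<n$, each summand of $\cK_e([j],\hat c)$
contains $P_n$ composed with a tangle that passes through $j$ strands. This gives
the second hypothesis. Doing this for all arcs in (\ref{Kbar}), we obtain
\begin{equation}\label{grbar}
\gr_F=B\Big(\bar X,\bigotimes_e\bar\cK_e,\bigotimes_e\bar Y_e\Big).
\end{equation}
Here $\bar Y_e\simeq V(\Tr P_n)$ and $\bar\cK_e\simeq\cK_e([n],\hat c)$, while
$\bar X$ is quasi-isomorphic to $X$ with all these projectors inserted.

Next consider the disks. The last complex is a bar complex over the categories
$\cB$ of the disks. Its bimodule is a tensor product of nets, one for each
vertex. Regard each disk as a triangle whose sides lie on the tubes. If the disk
meets $C$, that point counts as one of the sides. The bimodule is acyclic on any
matching with a turnback, so the subcategory $\cB'$ of those matchings has an
acyclic bar complex. If the triple at $D$ is not admissible, every matching has a
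turnback and $\gr_F$ is acyclic.

Otherwise exactly one matching $y$ has no turnback. Apply Lemma \ref{quot} with
$c=y$, taking for $\hat c$ the matching $y$ with projectors on its three sides.
The resulting algebra is quasi-isomorphic to $v^{m_D}V(\Theta_D)$, so it is
connected. The resulting bimodule is quasi-isomorphic to
\[v^{\sum_D2m_D-\sum_Dm_D}\bigotimes_wV(\Tet_w)
=v^{\sum_Dm_D}\bigotimes_wV(\Tet_w),\]
since each disk has two faces with $m_D$ arcs apiece and the two are glued
together. By Lemma \ref{bar} and Proposition \ref{tet}, $\bar X$ is tame, its
homology lies in degrees $\geq\sum_Dm_D+\sum_w(a_wb_w-N_w)$, and
$\chi(\bar X)=\prod_w\Tet_w/\prod_D\theta_D$.

The same argument applies to the solid torus that defines $\cK_e([n],\hat c)$. It
has equally many balls and rectangular walls, say $l$ of each. On a wall only the
identity matching has no turnback. The algebra of each wall is $v^nV(\Tr P_n)$,
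and the bimodule is the tensor product of $l$ copies of the same complex. By
Lemma \ref{bar}, $\bar\cK_e$ is connected and $\chi(\bar\cK_e)=1$.

Finally, $\bar Y_e$ has homology in degrees $\geq-n$ and Euler characteristic
$\Delta_n$. Apply Lemma \ref{bar} to (\ref{grbar}). \qed

\subsection{Colorings of Bounded Degree}
The ball at a vertex meets $\partial M$ in disks, which we call {\em corners}. A
corner is either one region of the net, or the union of two regions separated by
an arc of $C$. Adding $\partial_i$ raises the labels around each corner on
$\partial_i$ by one.

At a new vertex, name the edges so that $h=1$ is an arc of $C$. Then
$n_1-n_2=\pm1$ and $n_4-n_3=\pm1$, and these signs record the two adjacent
co-orientations. Since $g\leq\min(n_2+n_3,n_1+n_4)$, we have
$C_1=\max(n_1+n_3,n_2+n_4)$. Comparing the three columns gives
\begin{equation}\label{new}
a_w=0\ \text{ if the signs agree},\qquad
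a_wb_w=\tfrac12(n_2+n_3-g)\ \text{ if they do not}.
\end{equation}

Part (ii) of the next proposition extends the finiteness statements of
\cite[Section 4.1]{FK} to disconnected boundary.

\begin{prop}\label{proper}
\begin{itemize}
\item[{\bf(i)}] $L(F+\partial_i)=L(F)$ and $Q(F+\partial_i)\geq Q(F)$. If $F$ is
not coherent on $\partial_i$, then $Q(F+k\partial_i)\geq L(F)+k$.
\item[{\bf(ii)}] Let $T$ be efficient. For each $d$ there is a finite set
$\Phi_d$ of colorings such that every coloring with $Q\leq d$ has the form
$F_0+\sum_ik_i\partial_i$, with $F_0\in\Phi_d$ and $k_i\geq0$. The size of
$\Phi_d$ grows at most polynomially in $d$, and $Q$ is bounded below.
\end{itemize}
\end{prop}

\proof {\bf(i)} The handles induce a cell structure on $\partial_i$. Adding
$\partial_i$ raises $\sum N_w$, $\sum m_D$ and $\sum u_f$ by its numbers of
vertices, edges and faces. So $L$ changes by $-\chi(\partial_i)=0$. At an old
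vertex $a_w$ and $b_w$ do not change. At a new vertex use (\ref{new}). The
quantity $\frac12(n_2+n_3-g)$ never decreases, and it grows by at least one if
the arc $h$ lies on $\partial_i$.

{\bf(ii)} Fix the order of the column sums at each vertex. There are finitely
many ways to do so. Allow the annuli to carry any common color $\epsilon\geq0$.
The resulting monoid of colorings is finitely generated, and $L$, $a_w$ and $b_w$
are additive on it. A coloring with $\epsilon=1$ has the form
$F=F_0+\sum_jc_jF_j$. Here $F_0$ is a generator with $\epsilon=1$, and the $F_j$
are the generators with $\epsilon=0$, which are closed surfaces carried by $S$.

If all the $a_w(F_j)$ vanish, then $F_j$ is normal and $L(F_j)=-\chi(F_j)$. By
efficiency, either $L(F_j)\geq1$ or $F_j$ is a sum of the $\partial_i$. If some
$a_w(F_j)\geq1$, then $a_w(F)b_w(F)\geq c_j^2$. Therefore
\[Q(F)\geq L(F_0)+\sum_jc_jL(F_j)+\max_{F_j\text{ not normal}}c_j^2
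\geq{\sum_j}'c_j-\text{constant},\]
where the last sum omits the generators that are sums of boundary tori. \qed

\subsection{Adding a Torus}
\begin{prop}\label{stable}
Let $o$ be a co-orientation of $C\cap\partial_i$. The map
$\tau_o:H(\gr_F)\to H(\gr_{F+\partial_i})$ is zero unless $F$ is coherent on
$\partial_i$ with co-orientation $o$. If $F$ is coherent in this way and
$F-k\partial_i$ is a coloring, with $k\geq1$, then the map is an isomorphism in
degrees $<L(F)+2k$.
\end{prop}

\proof The surface $G_o$ adds a meridian at each end of a tube on $\partial_i$,
and it adds a collar to each matching. These are functors on the $\cK_e$ and the
$\cB$. They take objects below the maximum to objects below the new maximum, and
they preserve the presence of a turnback. So $\tau_o$ acts on each stage of the
proof of Proposition \ref{graded}.

Suppose that $F$ co-orients $C$ against $o$ at some disk. Then the collar creates
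a turnback in the one matching that had none. So the map on $\bar X$ factors
through the acyclic bar complex of $\cB'$, and $\tau_o$ is zero on $H(\gr_F)$.

Now assume coherence. On each disk the matching without turnbacks goes to the
matching without turnbacks. By the naturality of Lemma \ref{quot}, $\tau_o$ acts
on each of the nets $\Tet_w$, $\Theta_D$ and $\Tr P_n$ in the following way. At
each corner on $\partial_i$ it attaches a piece of $G_o$, and then it absorbs the
new strands into the boxes. We treat the corners one at a time.

A corner that misses $C$ is surrounded by at least $k$ nested circles. The piece
of $G_o$ is the birth of a new innermost circle. Absorb this circle into one box
using Lemma \ref{absorb}(ii). Then absorb it into the remaining boxes, in cyclic
order, using Lemma \ref{absorb}(i).

At a corner that meets $C$, let $\Omega_+$ be the region to which $o$ points, and
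let $\Omega_-$ be the other region. By coherence the arc of $C$ lies on a circle
bounding $\Omega_+$. Outside that circle, at least $k$ nested circles surround
$\Omega_+\cup\Omega_-$. The piece of $G_o$ consists of two disks. The first is an
isotopy that pushes the circle across $\Omega_-$. Absorb the displaced strand
into the boxes around $\Omega_-$, in order, using Lemma \ref{absorb}(i). The
second is the birth of a new circle around $\Omega_+$, which is absorbed as in
the previous paragraph.

Shift the three kinds of net by $v^{N_w}$, $v^{m_D}$ and $v^n$ respectively. They
then lie in degrees $\geq0$ by Lemma \ref{circles}. Each corner raises the shift
by one and contributes one birth. So the maps of shifted nets preserve degree,
and they are isomorphisms on homology in degrees $<2k$. Apply Lemma \ref{bar}
first to $\bar X$ and the $\bar\cK_e$, and then to (\ref{grbar}). The total shift
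is $L(F)$. \qed

\subsection{Spun Normal Surfaces}
Suppose that $\partial M$ consists of tori, and let $\gamma\in H_1(\partial M;\Z)$.
Represent $\gamma$ by a system $C$ which, on each torus, is empty or consists of
parallel essential curves oriented the same way. The orientation of $M$ converts
this orientation into a co-orientation $o$, by a convention fixed in the proof
below.

Make $C$ normal in the triangulation of $\partial M$. Draw each normal arc
between the vertex that it cuts off and the center of its triangle. The next
proposition is a form of the identification in \cite{GV}, where the case
$\gamma=0$ is done in detail. We need it for one co-orientation at a time.

\begin{prop}\label{spun}
$\cI_T^\alpha(\gamma)$ is the sum of $E_\infty(F)$ over the equivalence classes
of colorings that are coherent with co-orientation $o$ and have class $\alpha$.
\end{prop}

\proof Let $F$ be coherent with co-orientation $o$. Assign to each vertex the
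factor $\Tet_w$ divided by the square roots of its four thetas, as in \cite{FK},
and multiply by $v^{-C_{1,w}/2}$. Let the number of boundary tori added to $F$
tend to infinity. At an old vertex the limit is $(1-q)J(0,a_w,b_w)$, by
\cite[Section 3.2]{FK} and (\ref{J}).

At a new vertex, with $n_1=n_2+1$ and $n_4=n_3+1$, absorption gives
$\Tet_w=\theta(n_1,n_4,g)$. The quantity $v^{m}\theta$ tends to
$(q;q)_\infty/(1-q)$ if all three strand numbers grow, and to $1/(1-q)$ if one
color is $1$. It follows that the limit at a new vertex is $1-q$. Also
$v^n\Delta_n\to1/(1-q)$. Since $\chi(M)=0$, there are as many disk faces as
vertices. Hence
\begin{equation}\label{Einf}
E_\infty(F)=v^{L(F)}\prod_\sigma J(0,a_\sigma,b_\sigma).
\end{equation}

Define $x=x(F)$ as follows. To a quad type in $\sigma$ assign $(C_1-C')/2$, where
$C'$ is the sum of the colors on the two edges facing it. Then $x_\sigma$ is a
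permutation of $(0,a_\sigma,b_\sigma)$.

Let $u_e$ be the color at the center of the face of $S$ dual to $e$. A maximal
run of normal arcs of $C$ that turn the same way projects to a single arc
$\kappa$ in one such face. This arc separates the center from the corners of the
face that the run passes. Crossing $\kappa$ outward changes the color by
$\epsilon_\kappa=\pm1$, and the sign is opposite for left and right turns. So the
vector of column sums is $\sum_eu_eX_e-X_C$, where $X_C$ is the sum of the $X_c$
over the components of $C$. We fix the convention for $o$ so that this sign is
correct. Thus
\begin{equation}\label{x}
x=\tfrac12X_C-\tfrac12\sum_eu_eX_e+\tfrac12\sum_\sigma C_{1,\sigma}X_\sigma .
\end{equation}
Consequently $\partial x=\gamma$ and
$-\chi(x)=\frac12\sum_\sigma C_{1,\sigma}-\sum_eu_e$.

We claim that $-\chi(x)=L(F)$. For a function $u$ on the pieces of a face of $S$,
put
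\[\Lambda(u)=\sum_{\text{pieces}}u-\sum_{\text{double points}}\bar u
-\frac12\sum_{\text{ends of arcs}}\bar u,\]
where $\bar u$ is the mean of the adjacent values. At a new vertex,
$C_1/2=(n_1+n_2+n_3+n_4)/4$. Hence $L(F)$ is $\frac12\sum_\sigma C_{1,\sigma}$
minus the sum of $\Lambda$ over the faces of $S$. By Euler's formula
$\Lambda(1)=1$, and $\Lambda$ takes the value $\frac12$ on the indicator function
of one side of an arc. So the face dual to $e$ has
$\Lambda=u_e+\frac12\sum_\kappa\epsilon_\kappa$, summed over the arcs in that
face. Left and right runs alternate along each component of $C$, so the
$\epsilon_\kappa$ cancel in the total. This proves the claim, and (\ref{Einf}) is
the term of the index belonging to $x$.

It remains to check that $F\mapsto x(F)$ is a bijection on classes. Let $x$ be an
integer solution with $\partial x=\gamma$, normalized to have minimum zero in
each tetrahedron. It has the form (\ref{x}) for some real numbers $u_e$. Extend
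these to real colors on all faces, jumping by one in the direction of $o$.

In each tetrahedron the colors are those of the quads $x_\sigma$ together with
real numbers of triangles. Across a face of $T$ the strand numbers change by
integers. So the triangle numbers are congruent modulo $\Z$ on each boundary
torus. Adding real multiples of the $\partial_i$ makes them large integers, and
this gives a coloring $F$ with $x(F)=x$. Two such colorings differ by a normal
class without quads, so they are equivalent.

Finally, the surface of $F$ and the spun surface of $x(F)$ differ by cut and
paste and by pieces near $\partial M$. They therefore have the same class in
$H_2(M,\partial M;\Z/2)$. \qed

\section{The Invariant Sums}
Write $\cH_{p,d}$ for the part of $\cH$ in homological degree $p$ and degree $d$.
Ranks and traces of finitely generated $R$-modules are taken over the field of
fractions. Such a trace is integral over $R$, so it lies in $R$. Given $\gamma$,
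$C$ and $o$ as in Proposition \ref{spun}, let $o_i$ be the restriction of $o$ to
$\partial_i$, and put $\rho=\tau_{o_1}\cdots\tau_{o_r}$.

\begin{theorem}
Let $M$ be a compact connected oriented three-manifold with nonempty boundary and
no spherical boundary components. Let $T$ be an efficient ideal triangulation of
$M$.
\begin{itemize}
\item[{\bf(i)}] For every system of curves $C$ and every $d$, the $R$-module
$\cH_{*,d}(M,C)$ is finitely generated. It vanishes for $d\ll0$. The sum
(\ref{Z}) converges, and
\[Z_T(M,C)=\sum_{p,d}(-1)^pv^d\operatorname{rank}_R\cH_{p,d}(M,C).\]
In particular, $Z_T(M,C)$ does not depend on $T$.
\item[{\bf(ii)}] If $\partial M$ consists of tori, then $\rho$ is $R$-linear on
$\cH(M,C)$, and $\cI_T^\alpha(\gamma)$ is the coefficient of
$\tau_1\cdots\tau_r$ in
\[\sum_{p,d}(-1)^pv^d\operatorname{tr}\big(\rho\,\big|\,\cH^\alpha_{p,d}(M,C)\big).\]
In particular, for all $\alpha$ and $\gamma$, the 3D index
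$\cI_T^\alpha(\gamma)$ does not depend on $T$.
\end{itemize}
\end{theorem}

\proof {\bf(i)} Fix $d$ and work in degree $d$. Filter $K$ by $\sum_fu_f$, the
sum of the maxima. This filtration is bounded below and exhaustive, and $\tau_i$
raises it by a fixed positive weight. So there is a convergent spectral sequence
of graded $R$-modules, with
\[E^1=\bigoplus_FH(\gr_F)_d\ \Longrightarrow\ \cH_{*,d}(M,C).\]
By Proposition \ref{graded}, each summand is finite dimensional, and only
colorings with $Q(F)\leq d$ contribute. For $d\ll0$ there are none.

Write such a coloring as $F=F_0+\sum_jk_j\partial_j$, with $F_0\in\Phi_d$. Choose
$k\geq1$ so that $L(F_0)+k>d$ for all $F_0\in\Phi_d$. Suppose that $k_i>k$. By
Proposition \ref{proper}(i), $F$ is coherent on $\partial_i$, and
$Q(F-\partial_i)\leq d$. By Proposition \ref{stable}, exactly one of the $\tau_o$
in the sum $\tau_i$ can act nontrivially on $H(\gr_{F-\partial_i})_d$, and it
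maps this space isomorphically onto $H(\gr_F)_d$. Hence $E^1$ is generated by the
finitely many summands with all $k_i\leq k$.

The module $E^1$ splits over the equivalence classes of colorings, and finitely
many classes contribute. In each class the spaces $H(\gr_F)_d$ stabilize when
all the $k_i$ are large. The rank of that summand of $E^1$ is the stable
dimension. Therefore the limits and the sum in (\ref{Z}) exist. Moreover the
alternating sum of the ranks of $E^1$ is the coefficient of $v^d$ in $Z_T(M,C)$.

Since $R$ is Noetherian, the increasing chain of modules of boundaries in $E^1$
stabilizes. So the spectral sequence stops at a finite page. The alternating sum
of ranks is the same on every page, and $E^\infty$ is finitely generated.

Let $\tilde\cH$ be the Rees module of the filtered module $\cH_{*,d}$. It is a
finitely generated graded module over $R[z]$, with
\[\tilde\cH/z\tilde\cH=E^\infty,\qquad\tilde\cH/(z-1)\tilde\cH=\cH_{*,d}.\]
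Both $z$ and $z-1$ act injectively on it. So it is free after localizing at
either of the primes $(z)$ and $(z-1)$, and the two quotients have the same rank
in each homological degree. This proves the formula. Its right side is
independent of $T$ by Proposition \ref{inv}.

{\bf(ii)} If $C$ misses $\partial_i$, then $\tau_{o_i}=\tau_i$. Otherwise
$G_{o_i}$ is isotopic to the trace of a rotation of $\partial_i$ that carries
each curve of $C$ to the next. Conjugation by this rotation permutes the surfaces
$G_{o'}$, where $o'$ runs over all co-orientations of $C\cap\partial_i$. By
Proposition \ref{inv}, $\tau_{o_i}$ commutes with $\tau_i$ on homology. Thus
$\rho$ is $R$-linear on $\cH$.

The chain map $\rho$ raises the filtration by the weight of
$\tau_1\cdots\tau_r$, so it acts on the spectral sequence. By Proposition
\ref{stable} it acts on $E^1$ as $\tau_1\cdots\tau_r\,\pi$. Here $\pi$ is the
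projection onto the summands whose colorings are coherent with co-orientation
$o$. In particular $\rho$ is $R$-linear on every page. Restrict to the class
$\alpha$. By Proposition \ref{spun}, the alternating sum of the traces of $\rho$
on $E^1$ is $\tau_1\cdots\tau_r$ times the coefficient of $v^d$ in
$\cI^\alpha_T(\gamma)$. The same then holds on $E^\infty$.

The trace of $\rho$ on the Rees module is a homogeneous element of $R[z]$ whose
weight is that of $\tau_1\cdots\tau_r$. By the freeness noted above, it
specializes at $z=0$ to the trace on $E^\infty$, and at $z=1$ to the trace on
$\cH^\alpha_{*,d}$. By homogeneity its coefficient of $\tau_1\cdots\tau_r$ does
not involve $z$. So that coefficient is the same in the two traces. This proves
the formula, and Proposition \ref{inv} shows that it is independent of $T$. \qed

\begin{remark}
The theorem also gives the invariance of the numerical sums of \cite{FK}. The
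product formulas for $\Delta$ and $\theta$, and the formula for the $6j$-symbol
in \cite[Section 3.1]{FK}, show that the functions $v^{-Q(F)}E(F)$ are
holomorphic for $|v|<1$. They are bounded on compact sets, uniformly in $F$. By
Vitali's theorem and Proposition \ref{proper}, the limits and the sum in
(\ref{Z}) converge locally uniformly for $0<|v|<1$. The Laurent expansion of the
result is the formal series $Z_T(M,C)$. So its value at each $t$ with $0<|t|<1$
depends only on $(M,C)$.
\end{remark}

\begin{thebibliography}{GHHR}
\bibitem[Am]{Am} G. Amendola, {\em A calculus for ideal triangulations of
three-manifolds with embedded arcs}, Math. Nachr. {\bf 278} (2005), 975--994.
\bibitem[AF]{AF} M. Asaeda and C. Frohman, {\em A note on the Bar-Natan skein
module}, Internat. J. Math. {\bf 18} (2007).
\bibitem[BN]{BN} D. Bar-Natan, {\em Khovanov's homology for tangles and
cobordisms}, Geom. Topol. {\bf 9} (2005), 1443--1499.
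\bibitem[CHR]{CHR} D. Celoria, C. Hodgson and J. H. Rubinstein, {\em The 3D index
and Dehn filling}, arXiv:2509.09886.
\bibitem[CK]{CK} B. Cooper and V. Krushkal, {\em Categorification of the
Jones-Wenzl projectors}, Quantum Topol. {\bf 3} (2012).
\bibitem[DGG]{DGG} T. Dimofte, D. Gaiotto and S. Gukov, {\em 3-manifolds and 3d
indices}, Adv. Theor. Math. Phys. {\bf 17} (2013).
\bibitem[FK]{FK} C. Frohman and J. Kania-Bartoszynska, {\em The quantum content
of the normal surfaces in a three-manifold}, J. Knot Theory Ramifications
{\bf 17} (2008).
\bibitem[GHHR]{GHHR} S. Garoufalidis, C. Hodgson, N. Hoffman and J. H.
Rubinstein, {\em The 3D-index and normal surfaces}, arXiv:1604.02688.
\bibitem[GHRS]{GHRS} S. Garoufalidis, C. Hodgson, J. H. Rubinstein and
H. Segerman, {\em 1-efficient triangulations and the index of a cusped hyperbolic
3-manifold}, Geom. Topol. {\bf 19} (2015).
\bibitem[GK]{GK} S. Garoufalidis and R. Kashaev, {\em A meromorphic extension of
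the 3D index}, arXiv:1706.08132.
\bibitem[GV]{GV} S. Garoufalidis and R. van der Veen, {\em The FKB invariant is
the 3d index}, arXiv:2003.00283.
\bibitem[Ho]{Ho} M. Hogancamp, {\em A polynomial action on colored
$\mathfrak{sl}_2$ link homology}, arXiv:1405.2574.
\bibitem[HRW]{HRW} M. Hogancamp, D. Rose and P. Wedrich, {\em Bordered invariants
from Khovanov homology}, arXiv:2404.06301.
\bibitem[KL]{KL} L. Kauffman and S. Lins, {\em Temperley-Lieb Recoupling Theory
and Invariants of 3-Manifolds}, Ann. of Math. Studies {\bf 134}, Princeton, 1994.
\bibitem[MN]{MN} C. Manolescu and I. Neithalath, {\em Skein lasagna modules for
2-handlebodies}, J. Reine Angew. Math. {\bf 788} (2022).
\bibitem[MW]{MW} S. Morrison and K. Walker, {\em Blob homology}, Geom. Topol.
{\bf 16} (2012).
\bibitem[Ro]{Ro} L. Rozansky, {\em Khovanov homology of a unicolored B-adequate
link has a tail}, Quantum Topol. {\bf 5} (2014).
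\bibitem[TV]{TV} V. Turaev and O. Viro, {\em State sum invariants of 3-manifolds
and quantum $6j$-symbols}, Topology {\bf 31} (1992).
\end{thebibliography}
\end{document}
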